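\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\brak}[1]{\langle #1 \rangle}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\cinf}{C^\infty}
\newcommand{\del}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\nh}{\tfrac{n}{2}}
\newcommand{\Nsc}{N^{\rm sc}}
\newcommand{\rint}{\int^{\rm rel}}

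\begin{document}

\title[Trace formula for resonances]{The trace formula for resonances on geometrically finite hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a geometrically finite hyperbolic manifold of dimension $n+1$, with cusps of any rank and holonomy, we compute the order of the Selberg zeta function at every point in terms of the resonances, the Euler characteristic and the cusps. We deduce a Poisson formula relating resonances to closed geodesics. It always holds up to a remainder with arbitrarily fast exponential decay. It is exact under a weak arithmetic condition on the cusps, which is automatic in dimension three. As an application, we obtain lower bounds with the optimal exponent $n+1$ for the number of resonances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro.sec}

Let $\Gamma$ be a torsion-free discrete group of isometries of $\bbH^{n+1}$, $n\ge1$, with limit set $\Lambda_\Gamma$. The quotient $X=\Gamma\backslash\bbH^{n+1}$ is \emph{geometrically finite} if $\bar X:=\Gamma\backslash(\bar\bbH^{n+1}-\Lambda_\Gamma)$ is the union of a compact set and finitely many disjoint standard cusp regions \cite{Bow}. To describe a cusp $c$, place its parabolic point at infinity in the half-space $\{x>0,\ y\in\bbR^n\}$. The stabilizer $\Gamma_c$ acts on $y=(y_1,y_2)\in\bbR^{n-k}\times\bbR^k$ by
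$$
\gamma(y_1,y_2)=(A_\gamma y_1,\gamma y_2),\qquad A_\gamma\in O(n-k),
$$
where the action on $\bbR^k$ is isometric, free and cocompact. The cusp region is $\Gamma_c\backslash\{x^2+|y_1|^2\ge {\rm const}\}$. We call $k\in\{1,\dots,n\}$ the \emph{rank} of the cusp, and the closure $K_c$ of $\{A_\gamma\}$ its \emph{holonomy group}. The elements that act on $\bbR^k$ by translation form a lattice $T_c$ of finite index in $\Gamma_c$.

Let $\Delta$ be the positive Laplacian. Guillarmou-Mazzeo \cite{GM} proved that $R_X(s):=(\Delta-s(n-s))^{-1}$ continues meromorphically to $\bbC$. Its poles are the \emph{resonances}, with multiplicities $m_X(\zeta):=\rank\res_\zeta R_X(s)$. Even without cusps, these multiplicities need a correction at the points $\nh-\bbN_0$ before they can enter a trace formula. We build in the correction as follows. Give $\bar X$ the smooth structure in which $(x^2,y)$ are local coordinates, let $\rho^2$ be a boundary defining function, and set
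$$
G_X(s):=\rho^{-s}R_X(s)\rho^{s+2}:\ \cinf_0(\bar X)\to\cinf(\bar X).
$$
This family is meromorphic, with polar parts of finite rank (Proposition~\ref{green.prop}). The \emph{scattering multiplicity} is
\begin{equation}\label{nu.def}
\nu_X(\zeta):=\dim\bigl\{\text{polar parts at $\zeta$ of }G_X(s)f(s)\bigr\},
\end{equation}
where $f(s)$ runs over holomorphic germs with values in $\cinf_0(\bar X)$. It does not depend on $\rho$, and $\nu_X(\zeta)=m_X(\zeta)$ for $\zeta\notin\nh-\bbN_0$ (Lemma~\ref{num.lemma}).

For the model spaces these multiplicities are explicit. Let $\mathcal H_j^d$ be the space of homogeneous harmonic polynomials of degree $j$ on $\bbR^d\times\bbR^2$, with $O(d)$ acting on the first factor. For $j\in\bbN_0$ put
$$
\nu_0(-j):=\dim\mathcal H^n_j,\qquad
\nu_c(\tfrac k2-j):=\begin{cases}\dim(\mathcal H_j^{n-k})^{K_c}&k<n,\\ 1&k=n,\end{cases}
$$
and let $\nu_0$ and $\nu_c$ vanish at all other points.

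The Selberg zeta function is defined for $\re s>n$ by
$$
Z_X(s):=\exp\biggl(-\sum_\gamma\sum_{m=1}^\infty\frac1m\,
\frac{e^{-sm\ell_\gamma}}{\det(I-e^{-m\ell_\gamma}O_\gamma^m)}\biggr).
$$
Here $\gamma$ runs over the primitive oriented closed geodesics, with length $\ell_\gamma$ and holonomy $O_\gamma\in O(n)$. Our first result identifies its divisor.

\begin{theorem}\label{div.thm}
For $X$ geometrically finite, $Z_X(s)$ is meromorphic on $\bbC$, and its order at every $\zeta\in\bbC$ is
\begin{equation}\label{div.eq}
\ord_\zeta Z_X=\nu_X(\zeta)-\chi(X)\,\nu_0(\zeta)-\sum_c\nu_c(\zeta).
\end{equation}
\end{theorem}

For convex cocompact $X$ the divisor was determined by Patterson-Perry \cite{PP} and Bunke-Olbrich \cite{BO}. For finite volume, under restrictions on the cusps, see Gangolli-Warner \cite{GW} and Gon-Park \cite{GP}. Infinite-area surfaces were treated by Borthwick-Judge-Perry \cite{BJP}, and twisted zeta functions of orbisurfaces recently by Doll-Pohl \cite{DP}. In all of these works the cusps have maximal rank. The absence of torsion matters: Friedman \cite{Frm} found a cofinite orbifold whose zeta function is not meromorphic.

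\bigbreak
The main application is a trace formula, which was named as a goal for general geometrically finite groups in \cite[\S1.2]{GM}. Its geometric side is the measure
$$
\Theta(t):=\sum_\gamma\sum_{m=1}^\infty\frac{\ell_\gamma\,\delta(t-m\ell_\gamma)}{\det(I-e^{-m\ell_\gamma}O_\gamma^m)}.
$$
Infinite holonomy produces small divisors, which we measure in the manner of Borthwick-Guillarmou \cite{BG}. For each cusp, write the eigenvalues of $A_p$, $p\in T_c\subset\bbR^k$, as $e^{ib_l\cdot p}$ with $b_1,\dots,b_{n-k}\in\bbR^k$. Let $T_c^*:=\{b:\ b\cdot T_c\subset2\pi\bbZ\}$. Define $D(N)$ to be the maximum of $1$ and of the numbers $\log(1/|b|)$, over all cusps and all
$$
0\ne b\in\sum_l\beta_lb_l+T_c^*,\qquad \beta\in\bbN_0^{n-k},\quad|\beta|\le N.
$$
The \emph{Diophantine condition} of \cite{BG} is $D(N)=O(\log N)$. It holds for almost every choice of the $b_l$. It also holds when all the $K_c$ are finite, hence always when $\dim X\le3$. We will need only the much weaker condition
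\begin{equation}\label{arith}
D(N)=O(e^{\vep N})\quad\text{for every }\vep>0.
\end{equation}
For $f\in\cinf_0(0,\infty)$ we write
$$
\hat f(s):=\int e^{st}f(t)\,dt,\qquad
\|f\|_A:=\sum_{j=0}^{n+4}\int(1+t)e^{-At}|f^{(j)}(t)|\,dt.
$$

\begin{theorem}[Poisson formula]\label{poisson.thm}
Let $X$ be geometrically finite. For each $A\ge1$ there is a constant $C_A$ such that, for all $f\in\cinf_0(0,\infty)$,
\begin{equation}\label{local.eq}
\biggl|\brak{\Theta,f}-\sum_{\re\zeta>-A}\Bigl(\nu_X-\chi(X)\nu_0-\sum_c\nu_c\Bigr)(\zeta)\,\hat f(\zeta)\biggr|\le C_A\|f\|_A.
\end{equation}
If \eqref{arith} holds, then as distributions on $(0,\infty)$,
\begin{equation}\label{poisson.eq}
\sum_{\zeta}\nu_X(\zeta)e^{\zeta t}=\Theta(t)+\chi(X)\frac{\coth(t/2)}{(1-e^{-t})^n}+\sum_c\Theta_c(t),
\end{equation}
where
$$
\Theta_c(t):=\begin{cases}
\displaystyle e^{kt/2}\coth(t/2)\int_{K_c}\frac{da}{\det(I-e^{-t}a)}&k<n,\\[8pt]
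e^{nt/2}(1-e^{-t})^{-1}&k=n,
\end{cases}
$$
and $da$ is the Haar probability measure.
\end{theorem}

\medskip\noindent
\emph{Remarks:}
\begin{enumerate}
\item The formula was known for surfaces, by Guillop\'e-Zworski \cite{GZ99}, and for convex cocompact manifolds, by Perry \cite{Per} and Guillarmou-Naud \cite{GN}. In finite volume it is a form of Selberg's trace formula.
\item For an orientable three-manifold with $n_k$ cusps of rank $k$, the terms that follow $\Theta(t)$ add up to
$$
\chi(X)\frac{\coth(t/2)}{(1-e^{-t})^2}+\frac{n_1e^{t/2}\coth(t/2)+n_2e^t}{1-e^{-t}}.
$$
Thus $\nu_X$ determines $\Theta$, $\chi(X)$, $n_1$ and $n_2$.
\item We do not know whether \eqref{poisson.eq} survives in some form when \eqref{arith} fails.
\end{enumerate}

\medskip
Let $\Nsc(r):=\sum_{|\zeta|\le r}\nu_X(\zeta)$, and let $N^*(r)$ be the number of non-real resonances with $|\zeta|\le r$, counted with the multiplicities $m_X$.

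\begin{theorem}\label{lower.thm}
Let $X$ be geometrically finite.
\begin{enumerate}
\item[(i)] Suppose that $X$ has a closed geodesic, that $0<\vep<1$, and that $A>(n+1)(n+3)/\vep$. Then the number of resonances with $\re\zeta>-A$ and $|\zeta|\le r$ is not $O(r^{1-\vep})$.
\item[(ii)] Suppose that \eqref{arith} holds and $\chi(X)\ne0$. Then
$$
\limsup_{r\to\infty}\frac{\Nsc(r)}{r^{n+1}}>0,
$$
and under the Diophantine condition $\log\Nsc(r)/\log r\to n+1$. If $\chi(X)<0$, both statements also hold for $N^*(r)$.
\end{enumerate}
\end{theorem}

\medskip\noindent
\emph{Remarks:}
\begin{enumerate}
\item Under the Diophantine condition, \cite{BG} bounds the number of resonances by $O(r^{n+1}(\log r)^{n+2})$. By (ii) the exponent is optimal whenever $\chi(X)<0$. This covers every non-elementary geometrically finite three-manifold of infinite volume.
\item Earlier lower bounds \cite{GZ99,Per,B} exclude cusps of non-maximal rank. Those in \cite{Per,B} concern $\Nsc$ in general.
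\end{enumerate}

\bigbreak
Our starting point is the method of Borthwick \cite{B}. There the scattering matrix is compared with an operator glued from hyperbolic models, so that the difference is smoothing. The divisor of the resulting determinant is found by Gohberg-Sigal theory. Its growth is controlled by singular values on the $n$-dimensional boundary, with nearly analytic cutoffs and an order of expansion adapted to $s$. As noted in \cite[\S1]{BG}, such a determinant is hard to define when $\del\bar X$ is not compact. We apply the two halves of the method to different operators.

In \S\ref{param.sec} we construct $G_X(s)$ from the models. In \S\ref{trace.sec} we write $Z_X'/Z_X$ as a sum of traces of compactly supported smoothing operators, and in \S\ref{div.sec} we compute their poles. In \S\ref{transfer.sec} we express $Z_X$ through transfer operators on the compact sphere $S^n$, whose singular values are estimated in \S\ref{growth.sec}. Theorems~\ref{poisson.thm} and \ref{lower.thm} follow in \S\ref{poisson.sec} and \S\ref{lower.sec}.

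\section{Parametrix construction}\label{param.sec}

We follow the gluing scheme of Guillop\'e-Zworski \cite{GZ95} and \cite{GM}. As in Vasy's approach \cite{Vas}, our operators act on functions that are smooth in $x^2$ up to the boundary. This is the smooth structure of the Klein model, so isometries preserve it.

Let $Y$ be the disjoint union of the model cusps $\Gamma_c\backslash\bbH^{n+1}$, which may be empty. The letter $W$ stands for either $X$ or $Y$. We regard the union $U$ of the cusp regions as a subset of both $\bar X$ and $\bar Y$, and shrink it when convenient. Write $\mu:=\rho^2$, and take $\rho=x$ on $Y$ and on $U$.

We may assume that $|d\log\rho|=1$ near $\del\bar X$. Indeed, for $\rho=xe^\omega$ and $u=x^2$ this is the non-characteristic equation $4\omega_u+4u\omega_u^2+|\omega_y|^2=0$. If $dg$ is the hyperbolic volume, then $dw:=\mu^{n/2+1}dg$ is a smooth positive density on $\bar W$. Set
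$$
a:=s-\nh,\qquad P(s):=\rho^{-s-2}\bigl(\Delta-s(n-s)\bigr)\rho^s.
$$
When $\rho=x$ we have $P=-4\mu\del_\mu^2-4(a+1)\del_\mu+\Delta_y$, so $P(s)$ has smooth coefficients on $\bar W$. Recall that $\chi_+^a(\mu):=\mu_+^a/\Gamma(a+1)$ is an entire family of distributions, with $\chi_+^{-l}=\delta^{(l-1)}$ for $l\in\bbN$.

A family of operators is \emph{smoothing} if its kernel is $b(s;w,w')(\mu')_+^a\,dw'$, with $b$ meromorphic in $s$ with values in $\cinf(\bar W\times\bar W)$. If $b$ has compact support in $w$, this property is preserved by composition on the left with any meromorphic family $\cinf_0\to\cinf$.

Let $R_0(s)$ be the resolvent of $\bbH^{n+1}$. In an isometric chart of $\bar W$ we write $G_0:=\rho^{-s}R_0\rho^{s+2}$. We say that $G_W:=\rho^{-s}R_W\rho^{s+2}$ is a \emph{Green family} if:
\begin{enumerate}
\item[(a)] it continues meromorphically to $\bbC$ as a map $\cinf_0(\bar W)\to\cinf(\bar W)$, with polar parts of finite rank;
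\item[(b)] the kernels $(\rho\rho')^{-s}R_W$ off the diagonal of $\bar W\times \bar W$, and $(\rho\rho')^{-s}(R_W-R_0)$ near the diagonal, continue meromorphically as smooth functions.
\end{enumerate}

\begin{lemma}\label{model.lemma}
Let $\Gamma_c$ be a cusp group, or the trivial group with $k=0$. On $\Gamma_c\backslash([0,\infty)\times\bbR^n)$ the resolvent defines a Green family. Its poles are simple, and the residue at $\zeta$ has rank $\nu_c(\zeta)$, respectively $\nu_0(\zeta)$. The residue of $G_0$ at $s=-m$ has the kernel
\begin{equation}\label{Pi.eq}
(\rho\rho')^m\,C_m(\cosh d(w,w'))\,\chi_+^{-m-n/2}(\mu')\,dw',
\end{equation}
for a polynomial $C_m$.
\end{lemma}

\begin{proof}
The statement is invariant under a change of $\rho$, so take $\rho=x$. Let $q:=\mu+\mu'+|y-y'|^2$. By \cite[Lemma~2.1]{GZ95}, the kernel of $G_0$ with respect to $d\mu'dy'$ is, for $s>n$,
\begin{equation}\label{heat.eq}
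\begin{split}
&\frac{\pi^{-n/2}}4\sum_{j\ge0}\frac{\Gamma(s+2j)}{j!}\mu^j\chi_+^{a+j}(\mu')q^{-s-2j}\\
&\qquad=\frac{\pi^{-n/2}}4\int_0^\infty t^{s-1}e^{-tq}\sum_{j\ge0}\frac{(t^2\mu)^j}{j!}\chi_+^{a+j}(\mu')\,dt.
\end{split}
\end{equation}
The operator on the quotient is obtained by applying $G_0$ to invariant functions, or equivalently by summing over $\Gamma_c$. We split the integral at $t=1$.

The part $t\ge1$ equals $\frac14\int_1^\infty t^{-2}e^{-\Delta_y/4t}\mathcal B_a(t)\,dt$, where $\mathcal B_a$ acts in $\mu$ by
$$
\mathcal B_a(t)f:=\sum_je^{-t\mu}\frac{(t\mu)^j}{j!}\brak{g_{a+j},f},\qquad
g_b:=t^{b+1}\chi_+^b(\mu')e^{-t\mu'}.
$$
The identity $\del g_{b+1}=t(g_b-g_{b+1})$ gives
$$
\del_\mu\mathcal B_a=\mathcal B_{a+1}\del_\mu,\qquad
\mathcal B_a=\mathcal B_{a+N}(1-t^{-1}\del_\mu)^N.
$$
For $\re b\ge0$ and $\im b$ bounded, $\|g_b\|_{L^1}=\Gamma(\re b+1)/|\Gamma(b+1)|$ is bounded. Hence $\mathcal B_a(t)$ is bounded on the space of functions with all derivatives bounded, uniformly for $t\ge1$ and locally uniformly in $a$. So this part is an entire family $\cinf_0\to\cinf$.

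The last sum in \eqref{heat.eq} is $(\mu')^aE_a(t^2\mu\mu')$, where $E_a(u):=\sum u^j/(j!\,\Gamma(a+j+1))$. We have $E_a'=E_{a+1}$ and $|E_a(u)|\le C(1+u)^Ce^{2\sqrt u}$ for $u\ge0$. For bounded $\mu,\mu'$ and $t\ge1$, every derivative of $e^{-tq}E_a(t^2\mu\mu')$ is therefore at most
$$
C(t\brak{y-y'})^Ce^{-t((x-x')^2+|y-y'|^2)}.
$$
This can be integrated in $t$ and summed over $\Gamma_c$, except for a term with $\gamma w=w'$. That gives (b) for this part.

For $t\le1$ the summed integrand is
$$
t^{s-1}\sum_{\gamma\in\Gamma_c}e^{-t|\gamma y_2-y_2'|^2}\Psi(t;A_\gamma y_1),\qquad
\Psi(t;y_1):=e^{-tq_1}\sum_j\frac{(t^2\mu)^j}{j!}\chi_+^{a+j}(\mu'),
$$
with $q_1:=\mu+\mu'+|y_1-y_1'|^2$. Expand $\Psi=\sum_{m<N}t^m\Psi_m+O(t^N)$. The sum of the Gaussians is $O(t^{-k/2})$, and so is the sum of the absolute values of any of their derivatives. The remainder thus contributes a smoothing family that is holomorphic for $\re s>\frac k2-N$.

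Each $\Psi_m$ is a polynomial in $y_1$, so $p\mapsto\Psi_m(A_py_1)$ is a finite combination of characters of $T_c$. Poisson summation on each coset of $T_c$ gives
$$
\sum_\gamma e^{-t|\gamma y_2-y_2'|^2}\Psi_m(A_\gamma y_1)
=c\,t^{-k/2}\operatorname{Av}\Psi_m+O(e^{-c_m/t}),
$$
with all derivatives, where $c,c_m>0$ and $\operatorname{Av}$ is the average over $K_c$. This proves (b). It also shows that the only poles are simple ones at $s=\frac k2-m$, with residue a nonzero multiple of $\operatorname{Av}\Psi_m$.

At that point $a=-m-\frac d2$, with $d:=n-k$, and
$$
\Psi_m=(-1)^m\chi_+^a(\mu')\sum_{2j\le m}\frac{(\mu\mu')^jq_1^{m-2j}}{j!\,(m-2j)!\,(a+1)\cdots(a+j)}.
$$
For $d\ge1$ the sum is a multiple of $(xx')^m$ times the Gegenbauer polynomial of degree $m$ and index $d/2$ in $q_1/2xx'$. This gives \eqref{Pi.eq}. Put
$$
\xi(w):=\bigl(\tfrac12(1+\mu+|y_1|^2),\ \tfrac12(1-\mu-|y_1|^2),\ y_1\bigr),
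$$
so that the Minkowski products are $\brak{\xi,\xi}=\mu$ and $\brak{\xi,\xi'}=q_1/2$. By the addition theorem for spherical harmonics, the sum equals $\sum_ip_i(\xi)p_i^*(\xi')$. Here $\{p_i\}$ and $\{p_i^*\}$ are bases of the homogeneous polynomials of degree $m$ that solve the wave equation. As an $O(d)$-module, this space is $\mathcal H_m^d$.

The distributions $p_i^*\chi_+^a$ are linearly independent. A relation would require $a=-l$ with $l\in\bbN$, and a nonzero polynomial of degree at most $m$ in $\mu$ that is divisible by $\mu^l$. This is impossible because $l>m$. The rank is therefore $\dim(\mathcal H^d_m)^{K_c}$. For $d=0$ the sum is a multiple of $\mu^m+(\mu')^m$. Then $\Psi_m$ is a nonzero multiple of $\mu^m\chi_+^{-m}(\mu')$, which has rank one.
\end{proof}

Choose smooth functions $\psi,\psi_1$ that are supported in $U$ and equal to $1$ outside a compact subset of $\bar W$, with $\psi_1=1$ near $\supp\psi$. Write $\varphi:=1-\psi=\sum\varphi_i$, a finite sum with each $\varphi_i$ supported in a chart. Let $\tilde\varphi_i$ be supported in the same chart and equal to $1$ near $\supp\varphi_i$.

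\begin{proposition}\label{green.prop}
$G_X(s)$ is a Green family. For $W=X,Y$ we have $PG_W=G_WP=I$ on $\cinf_0(\bar W)$, and
\begin{equation}\label{cusp.id}
G_Y[P,\psi_1]G_W=\psi_1G_W-G_Y\psi_1,\qquad
G_W[P,\psi]G_Y=\psi G_Y-G_W\psi.
\end{equation}
\end{proposition}

\begin{proof}
Set $M:=\sum\tilde\varphi_iG_0\varphi_i+\psi_1G_Y\psi$. Then $PM=I-K$, where
$$
K:=-\sum[P,\tilde\varphi_i]G_0\varphi_i-[P,\psi_1]G_Y\psi.
$$
By Lemma~\ref{model.lemma}, $K$ is smoothing and has polar parts of finite rank. Its range consists of functions supported in a fixed compact set. On a given half-plane $\re s>-A$, it is thus a meromorphic family of compact operators on the $H^N(\bar X)$ functions supported in that set, provided $N$ is large.

The operator $\rho^{s+2}K\rho^{-s-2}=-\sum[\Delta,\tilde\varphi_i]R_0\varphi_i-[\Delta,\psi_1]R_Y\psi$ has norm $O(1/s)$ on $L^2(X)$ as $s\to+\infty$. So $I-K(s)$ is injective for large $s$. By the meromorphic Fredholm theorem \cite{GS}, $(I-K)^{-1}=I+K+K(I-K)^{-1}K$ is meromorphic on $\cinf_0(\bar X)$, with polar parts of finite rank. For large $s$,
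$$
G_X=M(I-K)^{-1}=M+M(I-K)^{-1}K.
$$
The last term is smoothing, and (a) and (b) follow.

For $\re s>n$, a solution of $(\Delta-s(n-s))u=f$ with $u,f\in L^2(W)$ must equal $R_Wf$. Applying this to $u\in\rho^s\cinf_0(\bar W)$, to $\psi_1R_Wf$ and to $\psi R_Yf$ gives the identities. They persist by continuation.
\end{proof}

\begin{lemma}\label{num.lemma}
For $\zeta\notin\nh-\bbN_0$ we have $\nu_X(\zeta)=m_X(\zeta)$.
\end{lemma}

\begin{proof}
We have $P(\mu^{j+1}u)=-4(j+1)(a+j+1)\mu^ju+O(\mu^{j+1})$. So any germ $f$ can be written as $Pu+f_1$, with $u,f_1$ holomorphic and $f_1$ vanishing to high order at $\del\bar X$. Then $G_Xf$ and $G_Xf_1$ have the same polar part. The space in \eqref{nu.def} is finite-dimensional, and the Taylor coefficients of $f_1$ can be approximated in $C^N$ by elements of $\cinf_0(X)$. It therefore suffices to take $f$ with values in $\cinf_0(X)$, and then $G_X$ may be replaced by $R_X$.

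Use $\lambda=s(n-s)$ as a local coordinate, with $\lambda_0=\zeta(n-\zeta)$. Let $\sum A_j(\lambda-\lambda_0)^{-j}$ be the polar part of $R_X$. The resolvent equations give $A_{j+1}=(\Delta-\lambda_0)A_j=A_j(\Delta-\lambda_0)$. The polar part of $R_Xf$ is thus determined by its residue in $\lambda$, which can be any element of the range of $A_1$. Hence $\nu_X(\zeta)=\rank A_1$. The residue in $s$ is $\sum c_j(\Delta-\lambda_0)^jA_1$ with $c_0\ne0$. It has the same rank, because $\Delta-\lambda_0$ is nilpotent on the range of $A_1$.
\end{proof}

\section{Relative traces}\label{trace.sec}

For a smoothing family with compact support in $w'$, define the trace by
$$
\tr:=\brak{\mu_+^a,\ b(s;w,w)\,dw}.
$$
It is meromorphic in $s$ and involves only the kernel near the diagonal. Cut off in $w$ and expand $b$ in a rapidly convergent series of tensor products. This shows that the family is locally meromorphic with values in the trace class of $H^N$, for large $N$, and that $\tr$ is its operator trace. In particular, the polar part of the trace is the trace of the polar part.

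The kernel of $[\Delta,\psi_1]R_W[\Delta,\psi]$ lies in $(\rho\rho')^{s+2}\cinf_0$, by property (b). Hence
$$
B_W:=[P,\psi_1]G_W[P,\psi]
$$
is smoothing, with compact support in $U\times U$. With primes denoting $\del_s$, define the meromorphic function
\begin{equation}\label{T.def}
T_W(s):=\sum_i\tr\bigl(P'(G_W-G_0)\varphi_i\bigr)+\tr(G_Y'B_W).
\end{equation}

\begin{proposition}\label{trace.prop}
For $\re s>n$, and any choice of the cutoffs, $Z_X'/Z_X=T_X-T_Y$.
\end{proposition}

\begin{proof}
Let $d_W(w):=(R_W-R_0)(s;w,w)\in\mu^s\cinf(\bar W)$ and
$$
\dot P:=\rho^{s+2}P'\rho^{-s}=2s-n+[\Delta,\log\rho].
$$
This is a first-order operator with bounded coefficients. Since the kernel of $R_W-R_0$ is symmetric, the restriction of $\dot P(R_W-R_0)$ to the diagonal is
$$
e_W:=(2s-n)d_W-\operatorname{div}(d_W\nabla\log\rho).
$$
The sum in \eqref{T.def} equals $\int_W\varphi e_W\,dg$.

Put $\hat B:=[\Delta,\psi_1](R_X-R_Y)[\Delta,\psi]$, which is of trace class on $L^2(Y)$. From \eqref{cusp.id} and $[\Delta,\psi_1]\psi=0$ we get
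$$
R_Y\hat BR_Y=-\psi_1(R_X-R_Y)\psi.
$$
This operator and its product with $\dot P$ are of trace class and have smooth kernels. Hence $\psi(d_X-d_Y)$ and $\psi(e_X-e_Y)$ are integrable. For real $\tau$, the operator $\rho^{-i\tau}R_Y(s+i\tau)\rho^{i\tau}$ inverts $\Delta-s(n-s)+i\tau\dot P+O(\tau^2)$ on the domain of $\Delta$. So $\rho^sG_Y'\rho^{-s-2}=-R_Y\dot PR_Y$, and
$$
\tr G_Y'(B_X-B_Y)=-\tr(\dot PR_Y\hat BR_Y)=\int_U\psi(e_X-e_Y)\,dg.
$$
On a complete manifold, an integrable vector field with integrable divergence has total divergence zero \cite{Gaf}. We may therefore integrate the divergence terms by parts. They cancel because $d\varphi=-d\psi$, and we obtain
\begin{equation}\label{three.int}
\frac{T_X-T_Y}{2s-n}=\int_X\varphi d_X\,dg+\int_U\psi(d_X-d_Y)\,dg-\int_Y\varphi d_Y\,dg.
\end{equation}

Now $d_X(w)=\sum_{\gamma\ne1}R_0(s;w,\gamma w)$. Each parabolic element lies in the stabilizer of exactly one parabolic point. So the parabolic terms add up to $\pi_*d_Y$, the sum of $d_Y$ over the fibers of the covering $\pi:Y\to X$. Since $\pi$ is injective on $U$, the loxodromic terms add up to
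$$
\varphi d_X+\psi(d_X-d_Y)-\pi_*(\varphi d_Y).
$$
Their integral over $X$ is thus \eqref{three.int}.

It remains to unfold this integral by conjugacy classes, which is justified by positivity for real $s$. Let $\gamma(x,y)=e^{-\ell}(x,Oy)$ be primitive. For $x'<x$ we have $\int R_0(s;x,y,x',0)\,dy=(x')^sx^{n-s}/(2s-n)$. The class of $\gamma^m$ therefore contributes
$$
\int_1^{e^\ell}\!\!\int_{\bbR^n}R_0(s;w,\gamma^mw)\,\frac{dy\,dx}{x^{n+1}}
=\frac{\ell e^{-sm\ell}}{(2s-n)\det(I-e^{-m\ell}O^m)}.
$$
These terms sum to $(2s-n)^{-1}Z_X'/Z_X$.
\end{proof}

\section{Divisor of the zeta function}\label{div.sec}

Fix $\zeta\in\bbC$ and write $z:=s-\zeta$. We use the following form of the Gohberg-Sigal factorization, which requires no function space at the cusps.

\begin{lemma}\label{gs.lemma}
Let $G(s):\cinf_0\to\cinf$ be meromorphic at $\zeta$, with polar part of finite rank, and define $\nu$ as in \eqref{nu.def}. There are integers $\kappa_i\ge1$ with sum $\nu$, and holomorphic germs $f_i$ of compactly supported functions and $\theta_i$ of compactly supported functionals, with these properties. The germs
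$$
u_i:=z^{\kappa_i}Gf_i,\qquad\omega_i:=z^{\kappa_i}\theta_iG,\qquad G-\sum_iz^{-\kappa_i}u_i\otimes\omega_i
$$
are holomorphic, and $\omega_i(f_i)=1$.
\end{lemma}

\begin{proof}
Suppose that the pole has order $\kappa\ge1$. Choose $f$ and $\theta$ that pair nontrivially through the leading coefficient, and multiply $f$ by a unit so that $\theta Gf=z^{-\kappa}$. Then $u$ and $\omega$ are holomorphic, and $\theta(u)=\omega(f)=1$. With the projections $\pi:=I-f\otimes\omega$ and $\tilde\pi:=I-u\otimes\theta$, we have
$$
G_1:=G-z^{-\kappa}u\otimes\omega=G\pi=\tilde\pi G.
$$
The space of polar parts for $G$ is the sum of those for $G_1$ and for $z^{-\kappa}u\otimes\omega$. The sum is direct because $\theta G_1=0$. So $G_1$ has multiplicity $\nu-\kappa$. Apply induction to $G_1$, and replace the resulting $f_i,\theta_i$ by $\pi f_i,\theta_i\tilde\pi$.
\end{proof}

Let $\Pi:=\res_\zeta G_0$ and $I_W:=\sum_i\tr(P'(\zeta)\Pi\varphi_i)$.

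\begin{lemma}\label{polar.lemma}
If $\psi_1$ is supported far enough out in the cusps, the polar part of $T_X-T_Y$ at $\zeta$ is
$$
z^{-1}\bigl(\nu_X(\zeta)-\nu_Y(\zeta)-I_X+I_Y\bigr).
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{gs.lemma} to $G_X$ and to $G_Y$, and let $\psi_1$ vanish near the supports of all the $f_i$ and $\theta_i$. With $Q:=\sum z^{\kappa_i}f_i\otimes\theta_i$ formed from the data for $Y$, the family
$$
\tilde G:=G_Y-G_YQG_Y
$$
is holomorphic at $\zeta$. Let $B:=B_X-B_Y$. By \eqref{cusp.id},
$$
G_YB=\psi_1(G_X-G_Y)[P,\psi],\qquad BG_Y=-[P,\psi_1](G_X-G_Y)\psi.
$$
Hence $QG_YB=Q'G_YB=BG_YQ=0$, and so $\tr((G_YQG_Y)'B)=0$. We may thus replace $G_Y'$ by $\tilde G'$ in both $T_X$ and $T_Y$ without changing their difference.

After this replacement, $G_0$ contributes $-I_W/z$ to the polar part of $T_W$. Each term $z^{-\kappa}u\otimes\omega$ of $G_W$ contributes the polar part of
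\begin{equation}\label{one.term}
z^{-\kappa}\Bigl(\omega(\varphi P'u)+\omega\bigl([P,\psi]\tilde G'[P,\psi_1]u\bigr)\Bigr).
\end{equation}
From \eqref{cusp.id} and the support conditions we get
$$
\tilde G[P,\psi_1]u=\psi_1u,\qquad\omega[P,\psi]\tilde G=-\omega\psi.
$$
Differentiate the first identity and apply $\omega[P,\psi]$. Since $\psi\,([P,\psi_1]u)'=0$, the second term in the parentheses in \eqref{one.term} equals $\omega([P,\psi]u')$.

For the first term, $Pu=z^\kappa f$ gives
$$
\varphi P'u=(z^\kappa f)'-P(\varphi u')-[P,\psi]u'.
$$
We also have $\omega P=z^\kappa\theta$ on $\cinf_0$. So \eqref{one.term} equals
$$
z^{-\kappa}\omega\bigl((z^\kappa f)'\bigr)-\theta(u')=\frac\kappa z+\text{holomorphic}.
$$
The $\kappa$'s add up to $\nu_W(\zeta)$.
\end{proof}

The next lemma rests on a relative version of Epstein's Gauss-Bonnet formula in \cite[Appendix~A]{PP}.

\begin{lemma}\label{euler.lemma}
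$I_X-I_Y=\chi(X)\nu_0(\zeta)$.
\end{lemma}

\begin{proof}
Both sides vanish unless $\zeta=-m$ with $m\in\bbN_0$, so let $a=-m-\nh$. For densities that agree on $U$, write $\rint:=\int_X\varphi-\int_Y\varphi$. This does not depend on $\varphi$.

Replace $\chi_+^a$ by $\chi_+^{a+\beta}$ in \eqref{Pi.eq}. The resulting trace is entire in $\beta$. The gradient of $C_m(\cosh d(w,w'))$ vanishes on the diagonal. Using $\dot P$, we see that $I_X-I_Y$ is the continuation to $\beta=0$ of
$$
\frac{C_m(1)}{\Gamma(a+\beta+1)}\rint(2a+\Delta\log\rho)\mu^\beta dg
=\frac{C_m(1)}{\Gamma(a+\beta+1)}\rint\bigl(2a+2\beta|d\log\rho|^2\bigr)\mu^\beta dg.
$$
If $n$ is odd, integrals of smooth functions against $\mu^\beta dg$ are regular at $\beta=0$. If $n$ is even, they have at most a simple pole, and $1/\Gamma(a+\beta+1)$ has a simple zero. In both cases the term with the factor $\beta$ drops out. Hence $I_X-I_Y=c_{n,m}\mathcal V$, where $\mathcal V$ is the value ($n$ odd) or the residue ($n$ even) of $\rint\mu^\beta dg$ at $\beta=0$.

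We claim that $\mathcal V=c_n\chi(X)$. For small $\vep$ the hypersurfaces $\{\mu=\vep\}$ are parallel. By the Jacobi equation, their area elements and principal curvatures are
$$
\vep^{-n/2}\prod_{i=1}^n(1-\lambda_i\vep)\,dh,\qquad\frac{1+\lambda_i\vep}{1-\lambda_i\vep},
$$
where $dh$ is a density and the $\lambda_i$ are the eigenvalues of a symmetric tensor on the boundary. Truncate $\{\mu\ge\vep\}$ in the cusps beyond $\supp\varphi$ and round the corners, in the same way in $X$ and $Y$. This gives compact manifolds $X_\vep$ and $Y_\vep$ with $\chi(X_\vep)=\chi(X)$. We have $\chi(Y_\vep)=0$, because $Y$ retracts to a union of compact flat manifolds. When we subtract Gauss-Bonnet formulas for $X_\vep$ and $Y_\vep$, the contributions of the truncation cancel.

For $n$ odd, the Chern-Gauss-Bonnet formula gives
$$
\chi(X)=c\rint_{\mu\ge\vep}dg+\vep^{-n/2}F(\vep),
$$
with $c\ne0$ and $F$ smooth at $0$. The constant term as $\vep\to0$ is $\chi(X)=c\mathcal V$.

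For $n$ even, the curvature operator of $\{\mu=\vep\}$ is diagonal in the principal frame. By the Gauss equation, its entries are $2\vep(\lambda_i+\lambda_j)/((1-\lambda_i\vep)(1-\lambda_j\vep))$. The Euler density is therefore a constant times $dh$ times the sum of $\prod(\lambda_i+\lambda_j)$ over all pairings of $\{1,\dots,n\}$. This is a nonzero multiple of $\sigma_{n/2}(\lambda)\,dh$, with $\sigma_{n/2}$ the elementary symmetric function. Thus
$$
2\chi(X)=\chi(\del X_\vep)-\chi(\del Y_\vep)=c\rint\sigma_{n/2}(\lambda)\,dh.
$$
On the other hand, $dg=\frac12\mu^{-n/2-1}\prod(1-\lambda_i\mu)\,d\mu\,dh$, so that $\mathcal V=\frac12(-1)^{n/2}\rint\sigma_{n/2}(\lambda)\,dh$. This proves the claim.

We conclude that $I_X-I_Y=c'_{n,m}\chi(X)$. To find the constant, take $X=\bbH^{n+1}$. Then $Y$ is empty, $T_X=0$ and $\chi(X)=1$. Lemmas~\ref{polar.lemma} and \ref{model.lemma} give $c'_{n,m}=\nu_0(-m)$.
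\end{proof}

\begin{proof}[Proof of Theorem~\ref{div.thm}]
By Proposition~\ref{trace.prop}, $Z_X'/Z_X$ is meromorphic on $\bbC$. Lemma~\ref{model.lemma} gives $\nu_Y=\sum_c\nu_c$. By Lemmas~\ref{polar.lemma} and \ref{euler.lemma}, all poles of $Z_X'/Z_X$ are simple, and the residues are the integers in \eqref{div.eq}.
\end{proof}

\section{Transfer operators}\label{transfer.sec}

To pass from the divisor to a trace formula we need growth estimates, and for these we write $Z_X$ in terms of determinants. Without cusps this can be done with Markov partitions \cite{Fri}. We use instead a smoothed version of Rips's contraction, on a complex built from light-cone vectors as in \cite{EP}. The link between such combinatorial flows, zeta functions and torsion goes back to Forman \cite{For}. In this section and the next we assume that $X$ has a closed geodesic, since otherwise $Z_X=1$.

Realize $\bbH^{n+1}$ as the future unit hyperboloid in Minkowski space, with $\cosh d(w,w')=\brak{w,w'}$. Points of $S^n$ are represented by future null vectors $\xi$. Let $\calC\subset\bbH^{n+1}$ be the convex hull of $\Lambda_\Gamma$. Let $V$ consist of the $\Gamma$-orbit of one point of $\calC$ and, for each cusp, the orbit of one future null vector fixed by $\Gamma_c$. A sum of two or more distinct elements of $V$ is timelike.

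There is an invariant family of disjoint horoballs at the parabolic points, outside of which $\Gamma$ acts cocompactly on $\calC$ \cite{Bow}. It follows that:
\begin{enumerate}
\item[(V1)] for $w$ in a compact set, only finitely many $v\in V$ satisfy $\brak{v,w}\le{\rm const}$;
\item[(V2)] for some $B_0\ge1$, every $w\in\calC$ satisfies $\brak{v,w}\le B_0$ for some $v\in V$;
\item[(V3)] the pairs $v\ne v'$ with $\brak{v,v'}\le{\rm const}$ form finitely many orbits.
\end{enumerate}
To see (V3) for two null vectors, apply (V1) at the point where the geodesic joining them leaves the horoball at $v$.

Fix $B$ with $B^2\ge8B_0(18B_0+1)$. The convex sets $U_v:=\{w\in\calC:\ \brak{v,w}<B\}$ cover $\calC$. Let $\calN$ be the nerve of this cover. If $U_v$ meets $U_{v'}$ and $v\ne v'$, then $\brak{v,v'}\le2B^2$ and $U_v\cap U_{v'}$ is bounded. So each edge lies in finitely many simplices, and $\calN$ is finite modulo $\Gamma$.

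For a simplex $\sigma$ put $v_\sigma:=\sum_{v\in\sigma}v$. If $\dim\sigma\ge1$, this vector is timelike and $\sigma$ has trivial stabilizer. Given $\xi$, let $|\sigma|_\xi:=\max_{v\in\sigma}\brak{v,\xi}$. We call $v\in\sigma$ \emph{high} if $\brak{v,\xi}>\frac12|\sigma|_\xi$.

\begin{lemma}\label{succ.lemma}
Let $\xi\in\Lambda_\Gamma$ and $v\in V$, with $\brak{v,\xi}=1$.
\begin{enumerate}
\item[(i)] Some $v'\in V$ satisfies $\brak{v',\xi}\le1/9$ and $\brak{v,v'}\le B^2/8$.
\item[(ii)] Suppose that $\brak{v',\xi}\le1/8$ and $\brak{v,v'}\le B^2/8$, that $v$ is high in $\sigma$, and that $w\in\bigcap_{u\in\sigma}U_u$. Then the ray from $w$ to $\xi$ meets $U_{v'}\cap\bigcap_{u\in\sigma}U_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There is a point $\beta v+9B_0\xi\in\calC$ with $\beta\ge(18B_0+1)^{-1}$. Apply (V2) to it.

(ii) Let $b:=\brak{w,\xi}$. The ray is $w_t=e^{-t}w+b^{-1}\sinh t\,\xi$. Choose $e^t=\max(1,Bb/2)$. Then $b^{-1}\sinh t=\frac B2e^{-t}\sinh t$, so for $u\in\sigma$,
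$$
\brak{u,w_t}<Be^{-t}(1+\sinh t)\le B.
$$
Ptolemy's inequality on $S^n$ gives, for future null vectors,
$$
\brak{v',w}\brak{v,\xi}\le2\brak{v',v}\brak{w,\xi}+2\brak{v',\xi}\brak{v,w}.
$$
By multilinearity this holds on the whole closed future cone. Hence $\brak{v',w}\le\frac B4(Bb+1)\le\frac{3B}4e^t$, and $\brak{v',w_t}\le\frac{3B}4+\frac B{32}<B$.
\end{proof}

Fix $0<\alpha<\alpha'<1$. All cutoffs from now on belong to the Gevrey class
\begin{equation}\label{gevrey}
|\del^\beta c|\le C^{|\beta|+1}(\beta!)^{1/\alpha'},
\end{equation}
which is closed under products and composition.

For $v\ne v'$ with $\brak{v,v'}\le B^2/8$, put $g_{vv'}(\xi):=\eta_1(\brak{v',\xi}/\brak{v,\xi})$. Here $\eta_1\ge0$ equals $1$ on $[0,\frac19]$ and is supported in $[0,\frac18)$. For all other pairs put $g_{vv'}=0$. By (V1), the sum $g_v:=\sum_{v'}g_{vv'}$ is locally finite where $\brak{v,\xi}>0$. Set $f_{vv'}:=g_{vv'}\,\eta_2(g_v)$, where $\eta_2(x)=1/x$ for $x\ge1$. These are equivariant Gevrey functions on $S^n$. By Lemma~\ref{succ.lemma}(i),
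$$
\sum_{v'}f_{vv'}(\xi)=1\quad\text{if }\xi\in\Lambda_\Gamma\text{ and }\brak{v,\xi}>0.
$$
Next let $\eta_3\ge0$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty]$. Define weights $\vartheta_v^\sigma(\xi)$ for $v\in\sigma$, with sum $1$, proportional to
$$
\prod_{u\in\sigma-\{v\}}\eta_3\bigl(\brak{u,\xi}/\brak{v,\xi}\bigr).
$$
Only high vertices have nonzero weight. Adding or removing a vertex that is not high leaves the weights unchanged.

Write oriented simplices as exterior products of vertices, and let $\sigma_i$ be $\sigma$ with its $i$-th vertex removed. For $\dim\sigma\ge1$ in the second formula, define
\begin{equation}\label{F.def}
h_\xi(\sigma):=\sum_{v\in\sigma}\sum_{v'}\vartheta^\sigma_v(\xi)f_{vv'}(\xi)\,v',\qquad
F_\xi\sigma:=\sum_i(-1)^i\bigl(h_\xi(\sigma)-h_\xi(\sigma_i)\bigr)\wedge\sigma_i.
\end{equation}
For $q$-simplices $\sigma,\tau\in\calN$, let $F_\xi(\sigma,\tau)$ be the coefficient of $\tau$ in $F_\xi\sigma$. It is a Gevrey function of $\xi\in S^n$.

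The $i$-th term of $F_\xi\sigma$ vanishes unless the $i$-th vertex is high. So each $\tau$ that occurs is obtained from $\sigma$ by replacing a high vertex with some $v'$ satisfying $\brak{v',\xi}\le|\sigma|_\xi/8$. On the support of $F_\xi(\sigma,\tau)$ we therefore have
\begin{equation}\label{contract}
|\tau|_\xi\le|\sigma|_\xi,\qquad
\brak{v_\tau,\xi}\le\Bigl(1-\frac3{8(q+1)}\Bigr)\brak{v_\sigma,\xi}.
\end{equation}

For $q\ge1$, choose representatives $\tau_1,\tau_2,\dots$ of the $q$-simplices modulo $\Gamma$. Let $S_i$ be the round sphere of null vectors with $\brak{v_{\tau_i},\xi}=1$. An element $\gamma\in\Gamma$ induces a conformal map $\Phi:S_i\to S_j$, with $|\Phi'(\xi)|=\brak{v_{\tau_i},\xi}/\brak{v_{\gamma^{-1}\tau_j},\xi}$. We define the transfer operator on $\bigoplus_i\cinf(S_i)$ by
\begin{equation}\label{L.def}
(L_q(s)u)_i(\xi):=\sum_{j}\sum_{\gamma\in\Gamma}F_\xi(\gamma^{-1}\tau_j,\tau_i)\,|\Phi'(\xi)|^s\,u_j(\Phi\xi).
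\end{equation}
By \eqref{contract}, the maps $\Phi$ contract uniformly on the supports of their coefficients.

\begin{lemma}\label{family.lemma}
Apart from finitely many, the nonzero terms of \eqref{L.def} fall into finitely many families $\gamma=p\gamma_1$. In each family, $p$ runs over all but finitely many elements of the translation lattice at a null vertex of $\tau_j$. The coefficient is independent of $p$ and vanishes near the preimage of that vertex.
\end{lemma}

\begin{proof}
If $F(\sigma,\tau)\ne0$, then $\sigma$ and $\tau$ share a facet. For fixed $\tau$ this leaves finitely many $\sigma$, unless the facet is a single null vertex $v$. In that case \eqref{F.def} gives
$$
F(u\wedge v,v\wedge v')=\vartheta_u^{u\wedge v}(f_{vv'}-f_{uv'}).
$$
By (V3), $u$ runs over finitely many orbits of the lattice fixing $v$. Since $\brak{u,v}$ is bounded, (V1) shows that $\brak{u,v'}\to\infty$ along these orbits. It also shows that $\brak{u,\xi}/\brak{v,\xi}\to\infty$ uniformly on $\supp f_{vv'}$. So the coefficient equals $f_{vv'}$ for all but finitely many $u$.
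\end{proof}

The power $L_q^m$ has the form \eqref{L.def}, with $F_\xi$ replaced by its $m$-th matrix power. Its \emph{flat trace} $\tr^\flat L_q^m$ is the sum of $c(\xi)|\Phi'(\xi)|^s/\det(I-\Phi'(\xi))$, over all terms $c\,|\Phi'|^s\,u\circ\Phi$ with $i=j$ and all fixed points $\xi\in\supp c$ of $\Phi$. In the families of Lemma~\ref{family.lemma} we have $|\Phi'|=O(|p|^{-2})$. Hence the sum of $\sup|c||\Phi'|^{\re s}$ over the terms of $L_q$ tends to $0$ as $\re s\to\infty$. It follows that $\sum_m\frac1m\tr^\flat L_q^m$ converges absolutely, term by term, and is bounded on some half-plane $\re s\ge s_0>n$.

\begin{proposition}\label{det.prop}
For $\re s\ge s_0$,
$$
\log Z_X(s)=\sum_{q\ge1}(-1)^qq\sum_{m=1}^\infty\frac1m\tr^\flat L_q(s)^m.
$$
\end{proposition}

\begin{proof}
By \eqref{contract}, only attracting fixed points of loxodromic elements contribute. Grouping the terms by conjugacy class gives
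$$
\tr^\flat L_q^m=\sum_\gamma\sum_{j\ge1}\frac{e^{-sj\ell_\gamma}}{\det(I-e^{-j\ell_\gamma}O_\gamma^j)}\sum_\tau F_\xi^m(\tau,\gamma^j\tau).
$$
Here $\gamma$ represents a primitive class, $\xi$ is its attracting fixed point, and $\tau$ runs over the $q$-simplices modulo powers of $\gamma$. For each $\gamma$ and $j$ we must show that
\begin{equation}\label{fuller}
\sum_{q\ge1}(-1)^{q+1}q\sum_m\frac1m\sum_\tau F_\xi^m(\tau,\gamma^j\tau)=\frac1j.
\end{equation}

Let $\calC_r$ be the set of points of $\calC$ within distance $r$ of the axis of $\gamma$, and let $\calN_r$ be the nerve of $\{U_v\cap\calC_r\}$. All these sets are convex, so $\calN_r$ is contractible. Its chain complex $C_*$ is finitely generated and free over $\bbC[z,z^{-1}]$, where $z$ acts as $\gamma$. The only homology is $\bbC[z,z^{-1}]/(1-z)$, in degree zero. The complexes $\calN_r$ exhaust $\calN$. By absolute convergence, it suffices to prove \eqref{fuller} with $\tau$ restricted to $\calN_r$.

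The point $\xi$ is not parabolic, and rays from $\calC_r$ to $\xi$ stay in $\calC_r$. By Lemma~\ref{succ.lemma}(ii), the formula $H\sigma:=h_\xi(\sigma)\wedge\sigma$ therefore defines a map $C_q\to C_{q+1}$. The added vertex is never high. Hence $H$ preserves $h_\xi(\sigma)$ and $|\sigma|_\xi$, and $H^2=0$. The coefficients of $h_\xi(\sigma)$ add up to $1$, so
$$
I-F_\xi=\del H+H\del.
$$
In degree zero we take this as the definition. Then $F_\xi v=h_\xi(v)$, and \eqref{contract} still holds.

As a basis $c_q$ of $C_q$, take the simplices with $1\le|\sigma|_\xi<e^{\ell_\gamma}$. In this basis the matrix of $H$ is independent of $z$. By \eqref{contract}, the matrix $F_q(z)$ of $F_\xi$ is polynomial in $z$, and $F_q(0)$ is nilpotent.

Over $\bbC(z)$ the map $\del H+H\del$ is thus invertible. It follows that $C_q=\del C_{q+1}\oplus HC_{q-1}$, and that $\del$ and $H$ give isomorphisms between $HC_q$ and $\del C_{q+1}$. Let $\delta_q$ be the determinant of $\del H$ on $\del C_{q+1}$, with $\delta_{-1}=1$. Then $\det(I-F_q)=\delta_q\delta_{q-1}$. Choose bases $b_q$ of $\del C_{q+1}$, and write $[\,\cdot/c_q]$ for the determinant of a change of basis. We obtain
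$$
\prod_q\det(I-F_q)^{(-1)^{q+1}q}=\prod_q\delta_q^{(-1)^q}
=\frac{\prod_q[\del Hb_q,Hb_{q-1}/c_q]^{(-1)^q}}{\prod_q[b_q,Hb_{q-1}/c_q]^{(-1)^q}}.
$$
The denominator is the torsion of the acyclic complex $(C_*,H)$. It is a nonzero constant, because the matrix of $H$ is constant. The numerator is the torsion of $(C_*,\del)$. Over a principal ideal domain, the torsion equals the alternating product of the orders of the homology modules, up to a unit \cite{Mil}. So the whole expression has the form $cz^l(1-z)$. The left side equals $1$ at $z=0$, and hence it equals $1-z$. Taking logarithms and comparing coefficients of $z^j$ gives \eqref{fuller}.
\end{proof}

\section{Growth estimates}\label{growth.sec}

Cover the spheres $S_i$ by small caps with nearly isometric M\"obius coordinates $x$, taking values in the unit ball of $\bbR^n$. We arrange that each null vertex of $\tau_i$ lies in the closure of only one cap. In that cap we take $x=\kappa y/|y|^2$, where $\kappa>0$ and $y$ is the cusp coordinate of \S\ref{intro.sec}.

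Decompose functions by a Gevrey partition of unity, and multiply each piece by the power of the conformal factor that makes $|\Phi'|$ the Euclidean derivative. This turns $L_q$ into a matrix of operators on the torus $\bbR^n/2\pi\bbZ^n$, with the same flat traces. By Lemma~\ref{family.lemma}, each entry is a finite sum of operators $u\mapsto c\,E(s)u$. Here $c$ is a cutoff satisfying \eqref{gevrey}, and $E(s)u$ is either a single term $|\Phi'|^su\circ\Phi$ or a cusp sum
\begin{equation}\label{cusp.sum}
E(s)u(x)=(\kappa|y'(x)|)^s\sum_{p\in T_c,\ |p|>p_0}|py|^{-2s}\,u\Bigl(\frac{\kappa\,py}{|py|^2}\Bigr).
\end{equation}
In \eqref{cusp.sum}, $y=y(x)$ is a M\"obius map that is finite on $\supp c$, and $p_0$ may be taken as large as we like.

For an integer $N\ge4n$, consider the region
\begin{equation}\label{region}
\re s\ge-N/4,\qquad d(s,\tfrac12\bbZ)\ge\tfrac18,
\end{equation}
and put
$$
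\Lambda:=(N+|s|)\log(N+|s|)+ND(N).
$$
Constants below are independent of $N$ and $s$. Let $e_l(x):=e^{il\cdot x}$ for $l\in\bbZ^n$.

\begin{lemma}\label{E.lemma}
$E(s)e_l$ extends holomorphically in $x$ to a fixed complex neighborhood of $\supp c$, and meromorphically in $s$. For some $\lambda<1$ and all $s$ in \eqref{region},
$$
|E(s)e_l(x)|\le e^{C\Lambda}\brak l^Ne^{\lambda|l||\im x|}.
$$
The poles are simple and lie in $\frac12(n-\bbN_0)$. For $\re s\ge-N/4$, the residues depend linearly on the $(N-1)$-jet of $e_l$ at $0$.
\end{lemma}

\begin{proof}
On a small neighborhood, all the maps satisfy $|\im\Phi(x)|\le\lambda|\im x|$. This settles the case of a single term.

In \eqref{cusp.sum} we extend $|py|^2$ as a bilinear square, and choose $p_0$ so that its real part is at least $|p|^2/2\ge1$. Following Mayer \cite{May}, we expand $e_l$ at $0$ to order $N$. The remainder in the $p$-th term is at most
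$$
e^{C(N+|s|)}\brak l^N|p|^{-2\re s-N}e^{\lambda|l||\im x|},
$$
which is summable for $\re s\ge-N/4$.

Use unitary complex coordinates in $y_1$ that diagonalize the $A_p$. Up to factors bounded by $e^{C(N+|s|)}\brak l^N$, each of the $O(N^n)$ remaining sums has the form
$$
S=\sum_{|p|>p_0}e^{ib_0\cdot p}(y_2+p)^{\beta_2}\bigl(y_1^2+(y_2+p)^2\bigr)^{-\sigma},\qquad\sigma:=s+|\beta_1|+|\beta_2|.
$$
Here $|\beta_1|+|\beta_2|<N$ and $b_0=\sum_j(\beta_1)_jb_j$. We write $\Gamma(\sigma)S$ as the integral of $t^{\sigma-1}$ against the corresponding sum of Gaussians. The range $t\ge1$ gives an entire function bounded by $e^{C\Lambda}$.

For $t\le1$ we add and subtract the terms with $|p|\le p_0$. The subtracted terms give functions bounded by $e^{C\Lambda}$ on \eqref{region}, and their poles are cancelled by $1/\Gamma(\sigma)$. By Poisson summation, the complete sum equals
$$
c\,t^{-k/2}e^{-ty_1^2}\sum_{b\in b_0+T_c^*}e^{-ib\cdot y_2}(-i\del_b)^{\beta_2}e^{-|b|^2/4t}.
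$$
Cauchy's estimate bounds the derivative by $(CN/t)^Ne^{-|b|^2/8t}$. Every nonzero $b$ satisfies $|b|\ge e^{-D(N)}$. So the terms with $b\ne0$ give an entire function bounded by
$$
(CN)^N\int_0^1t^{-CN}\exp\bigl(-e^{-2D(N)}/16t\bigr)\,dt\le e^{C\Lambda}.
$$
A term with $b=0$ vanishes unless $|\beta_2|$ is even. It is then a constant of size at most $(CN)^N$ times $t^{-(k+|\beta_2|)/2}e^{-ty_1^2}$. Termwise integration gives simple poles in $\frac k2-\bbN_0$, and the bound $e^{C\Lambda}$ on \eqref{region}. Finally, $|1/\Gamma(\sigma)|\le e^{C\Lambda}$.
\end{proof}

Gevrey spaces were used to estimate dynamical determinants by J\'ez\'equel \cite{Jez}. Since our maps contract, a simple Fourier weight is enough.

\begin{proposition}\label{growth.prop}
For every $\vep>0$, $Z_X$ is a finite product of integer powers of entire functions $h$, each of which satisfies
\begin{equation}\label{h.upper}
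\log|h(s)|\le C\bigl(A\,D(CA)+|s|\bigr)^{n+1+\vep}\quad\text{for }\re s\ge-A,\ A\ge1,
\end{equation}
and $\log|h(s)|\ge-C|s|^{n+2}$ on a line $\re s=s_0>n$.
\end{proposition}

\begin{proof}
Fix $\lambda<\lambda_1<1$, and let $s$ lie in \eqref{region}. For $l,m\in\bbZ^n$ put $g:=e_{-m}E(s)e_l$ and $J_{ml}:=\int cg\,dx$. Lemma~\ref{E.lemma} gives $|J_{ml}|\le e^{C\Lambda}\brak l^N$. We claim that
\begin{equation}\label{nonstat}
|J_{ml}|\le e^{C\Lambda}\brak l^Ne^{-c_1|m|^{\alpha'}}\quad\text{if }|m|>\lambda_1|l|,
\end{equation}
for some $c_1>0$. Let $\omega:=m/|m|$ and $r:=\vep_0|m|^{\alpha'-1}$, and put
$$
\tilde c(x,t):=\sum_{j\le|m|^{\alpha'}}\frac{(-it\del_\omega)^jc(x)}{j!}.
$$
If $\vep_0$ is small and $0\le t\le r$, then \eqref{gevrey} shows that $\tilde c$ is bounded and that $(\del_t+i\del_\omega)\tilde c=O(e^{-|m|^{\alpha'}})$. We have
$$
J_{ml}=\int\tilde c(x,r)g(x-ir\omega)\,dx-\int_0^r\!\!\int\bigl((\del_t+i\del_\omega)\tilde c\bigr)\,g(x-it\omega)\,dx\,dt.
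$$
Since $|g(x-it\omega)|\le e^{C\Lambda}\brak l^Ne^{-t(1-\lambda/\lambda_1)|m|}$, the claim follows.

Let $L_q$ act on the Hilbert space whose norm in each chart is given by $\sum_le^{2|l|^\alpha}|\hat u(l)|^2$. Its matrix entries are finite sums of terms $(2\pi)^{-n}e^{|m|^\alpha-|l|^\alpha}J_{ml}$. When $|m|\le\lambda_1|l|$ the weight gives decay, and otherwise \eqref{nonstat} does. Since $\brak l^Ne^{-c_2|l|^\alpha}\le e^{CN\log N}$ for any fixed $c_2>0$, all entries are bounded by $e^{C\Lambda-c_3(|m|^\alpha+|l|^\alpha)}$.

Thus $L_q(s)$ is a meromorphic family of trace class operators, and its $j$-th singular value is at most $e^{C\Lambda-c_4j^{\alpha/n}}$. Weyl's inequality gives
\begin{equation}\label{weyl}
\log|\det(I-L_q(s))|\le C\Lambda^{1+n/\alpha}\quad\text{on \eqref{region}}.
\end{equation}

For $\re s\ge s_0$, the same estimates show that the cusp sums converge in trace norm. The trace of a single term $u\mapsto c\,u\circ\Phi$ is $(2\pi)^{-n}\sum_l\int c\,e^{il\cdot(\Phi(x)-x)}dx$, which equals its flat trace by Poisson summation. Proposition~\ref{det.prop} therefore gives
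\begin{equation}\label{Z.det}
Z_X(s)=\prod_{q\ge1}\det(I-L_q(s))^{(-1)^{q+1}q}.
\end{equation}
The bound on the flat traces shows that each determinant is bounded away from zero for $\re s\ge s_0$.

By Lemma~\ref{E.lemma}, the pole of $L_q$ at $\frac12(n-j)$ is at most simple, with residue of rank $O((1+j)^n)$. This rank bounds the order of the pole of the determinant. Let $g_0$ be a canonical product of order $n+1$ with zeros of multiplicity $C(1+j)^n$ at these points. The standard lower bound for canonical products gives $\log|g_0|\ge-C|s|^{n+2}$ on $\re s=s_0$.

We take for $h$ the entire functions $g_0$ and $g_0\det(I-L_q)$. Choose $N$ comparable to $A$ in \eqref{weyl}, and fill in the excluded discs by the maximum principle. Since $Z_X$ does not depend on $\alpha$, we may take $\alpha$ close to $1$. This gives \eqref{h.upper}.
\end{proof}

Under the Diophantine condition, take $A=1+|s|$ in \eqref{h.upper}. Then $Z_X$ is a meromorphic function of order at most $n+1$. By \eqref{div.eq},
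\begin{equation}\label{upper}
\Nsc(r)=O(r^{n+1+\vep})\quad\text{for every }\vep>0,
\end{equation}
and Hadamard's theorem gives the factorization
$$
Z_X(s)=e^{p(s)}\,\mathcal P_X(s)\,\mathcal P_0(s)^{-\chi(X)}\prod_c\mathcal P_c(s)^{-1}.
$$
Here $p$ is a polynomial of degree at most $n+1$, and $\mathcal P_X,\mathcal P_0,\mathcal P_c$ are the products of genus $n+1$ with divisors $\nu_X,\nu_0,\nu_c$.

\section{Poisson formula}\label{poisson.sec}

We use Proposition~\ref{growth.prop} with $\vep=1$. For $A\ge1$ and $\tau\in\bbR$, let
$$
\Omega_{A,\tau}:=\{-A-1\le\re s\le s_0+1,\ |\im s-\tau|\le1\}.
$$

\begin{lemma}\label{L1.lemma}
With $M_A:=CA^2(A\,D(CA))^{n+2}$, we have
$$
\iint_{\Omega_{A,\tau}}\bigl|\log|Z_X|\bigr|+\sum_{\zeta\in\Omega_{A,\tau}}|\ord_\zeta Z_X|\le M_A\brak\tau^{n+2}.
$$
\end{lemma}

\begin{proof}
It suffices to treat each factor $h$. Consider the disc of radius $2(A+s_0+2)$ about $s_0+i\tau$. Proposition~\ref{growth.prop} bounds $\log|h|$ from above on this disc and from below at its center. The sub-mean value inequality then bounds the integral, and Jensen's formula bounds the number of zeros.
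\end{proof}

\begin{proof}[Proof of Theorem~\ref{poisson.thm}]
Let $\eta(\re s)$ equal $1$ on $[-A,s_0]$ and be supported in $(-A-1,s_0+1)$, with derivatives bounded independently of $A$. The function $\hat f$ is entire and decays rapidly in vertical strips. By Lemma~\ref{L1.lemma} we may therefore apply Green's formula:
$$
\sum_\zeta\ord_\zeta Z_X\cdot\eta(\re\zeta)\hat f(\zeta)=\frac1{2\pi}\iint\log|Z_X|\,\bigl(\eta''\hat f+2\eta'\hat f'\bigr).
$$
The integrand is supported in two strips. On the right-hand strip, integration by parts and Fourier inversion give
$$
\frac1{2\pi i}\int_{\re s=s_0}\frac{Z_X'}{Z_X}(s)\hat f(s)\,ds=\brak{\Theta,f}.
$$
For $\re s\le-A$, integration by parts in $t$ gives
$$
|\hat f(s)|+|\hat f'(s)|\le C\brak{\im s}^{-n-4}\|f\|_A.
$$
By Lemma~\ref{L1.lemma}, the left-hand strip contributes $O(M_A\|f\|_A)$. The same bound holds for the sum of $|\ord_\zeta Z_X|\,|\hat f(\zeta)|$ over $-A-1\le\re\zeta\le-A$. Together with \eqref{div.eq}, this proves \eqref{local.eq} with $C_A=CM_A$.

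Now assume \eqref{arith}, and let $\supp f\subset[t_0,\infty)$ with $t_0>0$. Then $M_A=O(e^{\vep A})$ for every $\vep>0$, while $\|f\|_A=O(e^{-At_0})$. Hence $\sum_\zeta\ord_\zeta Z_X\cdot\hat f(\zeta)$ converges absolutely, and its sum is $\brak{\Theta,f}$.

It remains to sum the model terms. For $a\in O(d)$ we have
$$
\sum_{j\ge0}x^j\tr\bigl(a|_{\mathcal H_j^d}\bigr)=\frac{1-x^2}{(1-x)^2\det(I-xa)}.
$$
Setting $x=e^{-t}$, we find that $\sum\nu_0(\zeta)e^{\zeta t}=\coth(t/2)(1-e^{-t})^{-n}$. Averaging over $K_c$ gives $\sum\nu_c(\zeta)e^{\zeta t}=\Theta_c(t)$ for $k<n$. For $k=n$ this sum is a geometric series.
\end{proof}

\section{Lower bounds on resonances}\label{lower.sec}

Part (i) of Theorem~\ref{lower.thm} follows the argument of Guillop\'e-Zworski \cite{GZ99}. Part (ii) uses the rescaling argument of Sj\"ostrand-Zworski \cite{SZ}, as in \cite{Per,B}. We keep track of signs so that the real poles can be discarded.

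\begin{proof}[Proof of Theorem~\ref{lower.thm}]
(i) Let $\ell$ be the length of a primitive closed geodesic, and let $T=m\ell$ with $m\to\infty$. Choose $f_0\in\cinf_0(-1,1)$ with $f_0\ge0$ and $f_0(0)=1$. Put
$$
f(t):=f_0\bigl((t-T)/b\bigr),\qquad b:=e^{-(n+1)T/\vep}.
$$
Since $\Theta$ is a positive measure, $\brak{\Theta,f}\ge2^{-n}\ell$. By the assumption on $A$, we have $\|f\|_A\le CTe^{-AT}b^{-n-3}\to0$.

For $-A<\re\zeta\le n$ we have $|\hat f(\zeta)|\le Cbe^{nT}(1+b|\zeta|)^{-2}$. In this strip the coefficient in \eqref{local.eq} differs from $m_X(\zeta)$ at only finitely many points. If the resonances there had counting function $O(r^{1-\vep})$, the sum in \eqref{local.eq} would be $O(e^{nT}b^\vep)=O(e^{-T})$. This is a contradiction.

(ii) Choose $f\in\cinf_0(1,2)$ with $f\ge0$ and $f\ne0$. Apply \eqref{poisson.eq} to $\lambda f(\lambda t)$, with $\lambda\to\infty$. There is a shortest closed geodesic, if there is any, so $\Theta$ does not contribute for large $\lambda$. As $t\to0$ we have $\Theta_c(t)=O(t^{-n})$, because $k\ge1$. Hence
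\begin{equation}\label{scaled}
\sum_\zeta\nu_X(\zeta)\hat f(\zeta/\lambda)=2\chi(X)\lambda^{n+1}\int t^{-n-1}f(t)\,dt+O(\lambda^n).
\end{equation}
The terms with $\zeta$ real are positive. If $\chi(X)<0$, the sum over the non-real $\zeta$ is therefore at most $-c\lambda^{n+1}$. For these $\zeta$ we have $\nu_X=m_X$, by Lemma~\ref{num.lemma}.

Let $N$ denote $\Nsc$, or else $N^*$ in the case $\chi(X)<0$. For $\re\zeta\le n$ and every $M$, we have $|\hat f(\zeta/\lambda)|\le C_M(1+|\zeta|/\lambda)^{-M}$. So \eqref{scaled} gives, for large $\lambda$,
$$
c\lambda^{n+1}\le C_M\int_{[0,\infty)}(1+r/\lambda)^{-M}\,dN(r).
$$
If $N(r)=o(r^{n+1})$, the right side would be $o(\lambda^{n+1})$ for $M=n+2$. This proves the first assertion.

Under the Diophantine condition we also have \eqref{upper}. Given $\vep>0$, the range $r>\lambda^{1+\vep}$ then contributes $O(1)$ once $M$ is large enough. Thus $N(\lambda^{1+\vep})\ge c_\vep\lambda^{n+1}$ for all large $\lambda$. Combined with \eqref{upper}, this gives $\log N(r)/\log r\to n+1$.
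\end{proof}

\end{document}
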